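\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\qin}{q_{\mathrm{in}}}
\newcommand{\qout}{q_{\mathrm{out}}}

\title{Quadratic Lower Bounds for Finding Cycles via Taut Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every constant $k$, a cycle of length $2k$ in an undirected graph with $n$
nodes and $m$ edges can be found in time $O(n^2)$ [Yuster and Zwick, 1997] and
in time $O(m^{2k/(k+1)})$ [Dahlgaard, Knudsen and St\"ockel, 2017]. Must the
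exponent approach $2$ as the cycle grows? Standard conjectures were known to
imply this only for combinatorial algorithms. For unrestricted algorithms the
lower bounds stopped at $m^{3/2}$, even in directed graphs, and the claim that
the exponent tends to $2$ has become an assumption of its own, the
\emph{$k$-Cycle Hypothesis}.

We prove that the $k$-Cycle Hypothesis follows from the hyperclique conjecture
of any one uniformity, and also from the $s$-Orthogonal Vectors conjecture.
Under the $3$-uniform hyperclique conjecture, every algorithm that detects
$2k$-cycles needs time $m^{2-O(\sqrt{\log k/k})}$, already when $m=O(n)$.

For shortest cycles we need a much weaker assumption. We reduce satisfiability
of nondeterministic branching programs with $\nu$ variables and size
$2^{o(\nu)}$ to the girth of an unweighted directed graph with
$2^{\nu/2+o(\nu)}$ edges. This gives tight $m^{2-o(1)}$ lower bounds for
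directed girth, shortest odd cycle and radius, and a tight $m^{1-o(1)}$ bound
for dynamic reachability between two fixed nodes. A deterministic polynomial
improvement for any of these problems would imply exponential formula lower
bounds for $\mathsf{E}^{\mathsf{NP}}$.

All of these results come from one construction. Using what we call
\emph{taut walks}, a cycle can consult a witness many times, in any prescribed
order, while each of its nodes stores only about half as many bits as the
witness has.
\end{abstract}

\section{Introduction}
This paper is about the time needed to decide whether a graph with $n$ nodes
and $m$ edges contains a $C_\ell$, that is, a simple cycle with exactly $\ell$
edges. For constant $\ell$ one can test whether a given node lies on a $C_\ell$
in $O(m)$ time~\cite{Monien,AYZ95}. Trying every node takes $O(nm)$ time, which
is quadratic in sparse graphs.

Faster algorithms are known for every fixed $\ell$, but their advantage
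vanishes as $\ell$ grows. The most favourable case is that of even cycles in
undirected graphs, where the theorem of Bondy and Simonovits~\cite{BS} lets one
assume that $m=O(n^{1+1/k})$ when looking for a $C_{2k}$. Yuster and
Zwick~\cite{YZ97} found a $C_{2k}$ in $O(n^2)$ time and suggested that this may
be optimal in terms of $n$. Dahlgaard, Knudsen and St\"ockel~\cite{DKS} refined
the bound to $O(m^{2k/(k+1)})$. They asked whether the exponent has to grow
with $k$, and what its true value is.

Lincoln and Vyas~\cite{LV} showed that for odd $k$ the exponent $2k/(k+1)$ is
conditionally optimal among \emph{combinatorial} algorithms, an informal class
that excludes fast matrix multiplication. Much less was known about all
algorithms. To our knowledge, the best lower bounds from an assumption that is
not itself about cycles had exponents tending to $3/2$, in both directed and
undirected graphs~\cite{LVW,LV}. They rest on the hardness of finding cliques
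in $3$-uniform hypergraphs. From the same assumption we obtain exponents
tending to $2$. Let $g(k)$ be the least positive integer that does not divide
$k$. Thus $g(k)=2$ for odd $k$, and $g(k)=O(\log k)$ always.

\begin{theorem}\label{thm:main}
Assume the $3$-uniform hyperclique conjecture (Conjecture~\ref{conj:hc} below).
\begin{enumerate}
\item For every fixed $k$ with $k\ge 9g(k)$, no algorithm detects a $C_{2k}$ in
undirected graphs in time $O\bigl(m^{2-4\sqrt{g(k)/k}}\bigr)$.
\item For every fixed $\ell\ge9$, no algorithm detects a $C_\ell$ in directed
graphs in time $O\bigl(m^{2-4/\sqrt{\ell}}\bigr)$. If $\ell$ is odd, the same
holds in undirected graphs.
\end{enumerate}
\end{theorem}

The hard instances in the first part have $m=\Theta(n)$. So the exponent $2$ of
Yuster and Zwick cannot be replaced by a smaller constant that works for all
$k$, whatever algebraic tools are used. Theorem~\ref{thm:main} determines the
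limit of the exponent, but not its value for any single $k$: the true exponent
for odd $k$ lies between $2-O(1/\sqrt k)$ and $2-2/(k+1)$. As observed
in~\cite{DKS}, a lower bound of $n^{2-o(1)}$ for a single $k$ would imply the
existence of $C_{2k}$-free graphs with $n^{1+1/k-o(1)}$ edges. Such graphs are
known only for $k=2,3,5$.

\subsection{Hardness assumptions}
The \emph{$k$-Cycle Hypothesis}~\cite{AHRVW} states that for every $\eps>0$
there is an $\ell$ such that a directed $C_\ell$ cannot be detected in time
$O(m^{2-\eps})$. It underlies lower bounds for dynamic distance
problems~\cite{AHRVW,PVW}, for approximating the directed girth~\cite{DV}, and
for shortest paths between $n$ given pairs~\cite{DJVW}. We derive it from
either of two older conjectures; see~\cite{LVW,VW} for their background.

An \emph{$s$-hyperclique} in an $h$-uniform hypergraph is a set of $s$ vertices,
every $h$ of which form a hyperedge. The following is a separate conjecture for
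each $h\ge3$, and it gets weaker as $h$ grows.

\begin{conjecture}[$h$-uniform hyperclique]\label{conj:hc}
For all $s>h$ and $\eps>0$, no algorithm detects an $s$-hyperclique in
$h$-uniform hypergraphs with $N$ vertices in time $O(N^{s-\eps})$.
\end{conjecture}

In the \emph{$s$-Orthogonal Vectors} problem ($s$-OV) we are given $s$ lists of
$N$ vectors from $\{0,1\}^d$. We must decide whether one vector can be picked
from each list so that the coordinatewise product of the picked vectors is zero.

\begin{conjecture}[$s$-OV]\label{conj:ov}
For all $s\ge2$ and $\eps>0$ there is a $c$ such that no algorithm solves
$s$-OV with $d\le c\log N$ in time $O(N^{s-\eps})$.
\end{conjecture}

\begin{theorem}\label{thm:hyp}
Let $0<\eps<1$. Suppose that for infinitely many $\ell$ a $C_\ell$ can be
detected in time $O(m^{2-\eps})$, either in directed or in undirected graphs.
Then for all fixed integers $t\ge h\ge3$ and $c\ge1$:
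\begin{enumerate}
\item a $2t$-hyperclique in an $h$-uniform hypergraph can be detected in time
$N^{(2-\eps)(t+h-1)+o(1)}$;
\item $2t$-OV with $d\le c\log N$ can be solved in time
$N^{(2-\eps)(t+3)+o(1)}$.
\end{enumerate}
Consequently the $k$-Cycle Hypothesis follows from Conjecture~\ref{conj:hc} for
any one value of $h$, and it also follows from Conjecture~\ref{conj:ov}.
\end{theorem}

For large $t$ both algorithms save about an $\eps/2$ fraction of the
brute-force exponent $2t$, whatever the values of $h$ and $c$. This is far more
than is needed to refute the conjectures.

\subsection{Other results}
Several hypotheses of fine-grained complexity were refuted in 2026. Alman and
Vassilevska Williams~\cite{AV} gave a truly subcubic algorithm for all-pairs
shortest paths. This also speeds up the search for minimum-weight cliques,
whose hardness was the basis of the $mn$ lower bounds for shortest cycles and
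related problems in sparse weighted graphs~\cite{LVW,AR}. Satisfiability of CNF
formulas of bounded width has been shown to take subexponential time (see the
account in~\cite{ALSX}). We know of no refutation of Conjecture~\ref{conj:hc}
or~\ref{conj:ov}, but there is good reason to assume as little as possible.
When the length of the cycle may grow, we can use an assumption of the kind
introduced by Abboud, Hansen, Vassilevska Williams and Williams~\cite{AHVW}.

A \emph{nondeterministic branching program} is a directed graph with a source
and a sink, in which each edge is labelled by a literal or by the constant $1$.
It accepts a truth assignment if some path from the source to the sink has only
true labels. Its \emph{size} is its number of nodes and edges.

\begin{conjecture}\label{conj:bp}
There is no $\delta>0$ such that satisfiability of nondeterministic branching
programs with $\nu$ variables and size at most $2^{\delta\nu}$ can be decided in
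time $O(2^{(1-\delta)\nu})$.
\end{conjecture}

Boolean formulas have branching programs of polynomially related size. So
Conjecture~\ref{conj:bp} holds unless exhaustive search can be beaten by an
exponential factor on all formulas of size $2^{o(\nu)}$. It is also the weakest
of our three conjectures.

\begin{proposition}\label{prop:weak}
Conjecture~\ref{conj:bp} follows from Conjecture~\ref{conj:hc} for any one value
of $h$, and it also follows from Conjecture~\ref{conj:ov}.
\end{proposition}

\begin{theorem}\label{thm:bp}
Let $0<\eps<1$, and suppose that one of the following is possible in unweighted
graphs:
\begin{enumerate}
\item approximating the girth of a directed graph within a factor smaller
than $2$ in time $O(m^{2-\eps})$;
\item computing the length of a shortest odd cycle of an undirected graph in
time $O(m^{2-\eps})$;
\item computing the radius of an undirected graph in time $O(m^{2-\eps})$;
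\item maintaining whether one fixed node can reach another in a directed
acyclic graph under edge insertions and deletions, with preprocessing time
$O(m^{2-\eps})$ and amortized time $O(m^{1-\eps})$ per operation.
\end{enumerate}
Then satisfiability of nondeterministic branching programs with $\nu$ variables
and size $S$, where $2\le S\le2^\nu$, can be decided in time
\[
2^{(1-\eps/2)\nu+O(\sqrt{\nu\log S})}.
\]
In particular, Conjecture~\ref{conj:bp} is false.
\end{theorem}

All four lower bounds are tight. The first three problems are solved by a
breadth-first search from every node, and the fourth by one search per
operation. The factor $2$ is also tight, since Chechik and Lifshitz~\cite{CL}
compute a $2$-approximation of the directed girth in time $\tilde O(m\sqrt n)$.
The earlier quadratic lower bound for the radius~\cite{AVW} assumes the Hitting
Set conjecture.

By~\cite{AHVW}, a deterministic $O((2-\delta)^\nu)$-time satisfiability
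algorithm for formulas of size $2^{o(\nu)}$, for any $\delta>0$, implies that
$\mathsf{E}^{\mathsf{NP}}$ does not have formulas of size $2^{o(\nu)}$. Our
reductions are deterministic, so a deterministic algorithm for any item of
Theorem~\ref{thm:bp} would prove this lower bound.

\subsection{Checkers}\label{sec:checkers}
A directed graph is \emph{$L$-layered} if its nodes are partitioned into
$V_0,\dots,V_{L-1}$ and every edge goes from some $V_i$ to $V_{(i+1)\bmod L}$.
The length of every directed cycle in such a graph is a multiple of $L$. We call
a directed cycle of length exactly $L$ a \emph{round trip}. We now describe the
computations that a round trip can simulate.

Fix positive integers $t,r,D$ and $B\ge2$, and let $U=\{0,\dots,B-1\}^D$. A
\emph{witness} is a tuple $z=(z_1,\dots,z_t)$ with $z_a=(u_a,w_a)\in U^2$. We
call the indices $a\in[t]$ \emph{registers}, and we call $u_a$ and $w_a$ the two
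\emph{halves} of register $a$.

\begin{definition}\label{def:view}
A \emph{schedule} is a sequence $R_1,\dots,R_T$ of $T\ge2$ subsets of $[t]$ in
which every register occurs exactly $r$ times. It is executed twice: we put
$R_{T+i}=R_i$ and say that \emph{step} $i\in[2T]$ \emph{reads} the registers in
$R_i$. Let $j(a,i)$ be the number of steps among $1,\dots,i$ that read $a$. The
\emph{view} of a witness $z$ at step $i$, written $z|_i$, consists of
\begin{itemize}
\item both $u_a$ and $w_a$, for every $a\in R_i$;
\item $w_a$, for every $a\notin R_i$ with $j(a,i)=r$;
\item $u_a$, for every $a\notin R_i$ with $j(a,i)=2r$.
\end{itemize}
\end{definition}

\begin{definition}
A \emph{checker} consists of a schedule, a finite set $Q$ of states with two
distinguished elements $\qin$ and $\qout$ (possibly equal), and predicates
$P_1,\dots,P_{2T}$. It \emph{accepts} $z$ if there are states
$q_0=\qin,q_1,\dots,q_{2T}=\qout$ such that $P_i(q_{i-1},z|_i,q_i)$ holds for
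all $i\in[2T]$.
\end{definition}

There are $|U|^{2t}$ witnesses. Our main lemma searches through all of them
with a graph whose size, in our applications, is close to the square root of
this number.

\begin{lemma}\label{lem:main}
Consider a checker with $|R_i|\le\rho$ for all $i$, and let
\[
M=2T\cdot(16rtDB^2+1)\cdot|Q|^2\cdot(2r)^{Dt}\cdot|U|^{t+\rho}.
\]
There is a $2T$-layered graph with at most $M$ nodes and at most $M$ edges that
has a round trip if and only if the checker accepts some witness. It can be
built deterministically with at most $M$ evaluations of the predicates and
$M(\log M)^{O(1)}$ further time.
\end{lemma}

\subsection{Techniques and overview}
The reduction of Lincoln, Vassilevska Williams and Williams~\cite{LVW} also
builds a layered graph. There each vertex of the hyperclique is stored in the
names of the nodes along one interval of layers. A hyperedge can be tested only
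where three intervals meet, and so the intervals cover about two thirds of the
circle. This is the source of the exponent $3/2$. One would like to forget a
vertex and guess it again later, but nothing forces the two guesses to agree.

We force them to agree by convexity. For a register $(u,w)$ a node stores a
single lattice point $y$, which takes little more space than $u$ alone. During
a round trip this point should move from $ru$ to $rw$ in $r$ equal moves, and
then from $rw$ to $-ru$ in $r$ equal moves. It moves once each time the register
is read. A single position reveals only about half of the register, but two
consecutive positions determine all of it. So the edge that makes a move knows
both $u$ and $w$.

A walk could cheat by making unequal moves. To detect this, the nodes also keep
a running sum of the squared lengths of the moves. Given the three corner
points, this sum is smallest exactly when the moves on each leg are equal, and
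then it is
\[
r\norm{w-u}^2+r\norm{w+u}^2=2r\norm u^2+2r\norm w^2 .
\]
The inner product of $u$ and $w$ has cancelled, which is why we return to $-ru$
rather than to $ru$. Each remaining term can be subtracted at the corner where
it is known. Honest walks then have total cost zero, and we call them
\emph{taut}. All other closed walks have positive cost, so one short counter
serves all registers at once.

The corners have a second use. A register that rests at a corner exposes one of
its halves at no cost. This lets us test all triples of vertices while reading
only pairs of registers, and it gives the square root in
Theorem~\ref{thm:main}.

\subsection{Related work}
\paragraph{Upper bounds.}
Alon, Yuster and Zwick~\cite{AYZ97} find a directed $C_\ell$ in time
$O(m^{2-1/\lceil\ell/2\rceil})$. Fast matrix multiplication improves on
this~\cite{YZ04,DVV}, so the restriction to combinatorial algorithms matters
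for cycle problems. If the matrix multiplication exponent is $2$, the resulting
exponent for odd $\ell$ is $2(\ell+1)/(\ell+3)$~\cite{DVV}. For recent work on
listing even cycles, see~\cite{NNP}.

\paragraph{Lower bounds.}
Under Conjecture~\ref{conj:hc} with $h=3$, the exponent for directed $C_\ell$
was known to be at least $\ell/(\ell-\lceil\ell/3\rceil+1)$~\cite{LVW}. Our
proof first passes $3/2$ at $\ell=42$, where it gives $14/9$. For short
undirected cycles, superlinear lower bounds follow from the hardness of triangle
detection~\cite{ABKZ}. The gadgets that take us from layered graphs to the other
problems are adapted from earlier work: subdividing edges to obtain even
cycles~\cite{DKS,LV}, the factor $2$ gap for the girth~\cite{DV}, the radius
gadget~\cite{AGV,LVW}, and the dynamic simulation~\cite{PVW}. We prove the
versions that we need.

\paragraph{Convexity.}
Forcing equality by a sum of squares goes back to Behrend~\cite{Behrend}.
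Layered graphs in which the relevant paths or cycles are straight lines appear
in property testing~\cite{Alon} and in lower bounds for shortcuts, spanners and
distance labels~\cite{Hesse,AB,KUZ}. The closest idea to ours is that parties on
a ring can test equality of their inputs while each link carries only half an
input. This was shown by Alon, Efremenko and Sudakov~\cite{AES} and, in the
language of tensors, by Vrana and Christandl~\cite{VC}. What is new here is the
use of this effect to give a cycle repeated access to all parts of a witness,
and the lower bounds that follow.

\subsection{Notation}
We write $[t]=\{1,\dots,t\}$. Logarithms are to base $2$ and $\norm\cdot$ is the
Euclidean norm. Algorithms run on a word RAM and may be randomized with bounded
error. Graphs are given by adjacency lists. We delete isolated nodes before
calling an algorithm, so that $n\le2m$.

\section{Hardness of cycles of fixed length}\label{sec:fixed}
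We first derive Theorems~\ref{thm:main} and~\ref{thm:hyp} from
Lemma~\ref{lem:main}, whose proof is in Section~\ref{sec:taut}. We also use the
following routine lemma, which is proved in Section~\ref{sec:omitted}.

\begin{lemma}\label{lem:subdivide}
Let $G$ be an $L$-layered graph with $m$ edges, where $L\ge3$. In each of the
following cases one can build, in time $O(\ell m)$, a graph $G'$ with at most
$\ell m$ edges that contains a $C_\ell$ if and only if $G$ has a round trip.
\begin{enumerate}
\item[(a)] $\ell\ge L$. Here $G'$ is directed and $\ell$-layered.
\item[(b)] $\ell\ge L$ is odd. Here $G'$ is undirected and has no odd cycle
shorter than $\ell$.
\item[(c)] $\ell=2k$ and $k\ge g(k)L$. Here $G'$ is undirected and has at most
twice as many edges as nodes.
\end{enumerate}
\end{lemma}

Throughout this section $N$ is large, and we take $D=\lceil\sqrt{\log N}\,\rceil$
and $B=2^{\lceil(\log N)/D\rceil}$. Then $B\le2^D$ and $N\le|U|\le2^DN$. If
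$t$, $r$ and $T$ are constants, the bound of Lemma~\ref{lem:main} is therefore
\begin{equation}\label{eq:size}
M=|Q|^2\cdot N^{t+\rho}\cdot2^{O(\sqrt{\log N})}.
\end{equation}

\begin{lemma}\label{lem:hc}
Fix $t\ge h\ge3$ and let $L=2\binom{t}{h-1}$. Given an $h$-uniform hypergraph
with $N$ vertices, one can build in time $N^{t+h-1+o(1)}$ an $L$-layered graph
that has a round trip if and only if the hypergraph has a $2t$-hyperclique.
\end{lemma}

\begin{proof}
Identify the vertices with distinct elements of $U$. The schedule lists all
subsets of $[t]$ of size $h-1$, in non-decreasing order of their smallest
element. Thus $T=\binom t{h-1}$, $r=\binom{t-1}{h-2}$ and $\rho=h-1$. There is
only one state. The predicate $P_i$ requires that the halves in the view are
distinct vertices and that every $h$ of them form a hyperedge. We evaluate it
using a table of size $N^h$.

If the $2t$ halves of $z$ form a hyperclique, then $z$ is accepted. For the
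converse it suffices to show that any $h$ halves occur together in some view.
If they belong to at most $h-1$ registers, then some step reads all of these
registers. Otherwise they belong to registers $a_1<a_2<\dots<a_h$, one to each.
Let $i\le T$ be the step with $R_i=\{a_2,\dots,a_h\}$. Every set that contains
$a_1$ has smallest element below $a_2$, so it precedes $R_i$ in the schedule.
Hence $j(a_1,i)=r$ and $j(a_1,T+i)=2r$. The view at step $i$ therefore contains
$w_{a_1}$, and the view at step $T+i$ contains $u_{a_1}$. Both views contain all
halves of $a_2,\dots,a_h$, so one of them contains the given $h$ halves.

The lemma now follows from Lemma~\ref{lem:main} and~\eqref{eq:size}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $x=k/g(k)$ in the first part and $x=\ell$ in the second. Suppose that the
cycle can be detected in time $O(m^\alpha)$, where $\alpha=2-4/\sqrt x$. Let
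$t=\lfloor\sqrt x\rfloor\ge3$. Lemma~\ref{lem:hc} with $h=3$ reduces the
detection of a $2t$-hyperclique to the detection of a round trip in an
$L$-layered graph with $N^{t+2+o(1)}$ edges, where $L=t(t-1)\le x$. So
Lemma~\ref{lem:subdivide} applies, and it increases the size by a constant
factor only. Altogether we detect a $2t$-hyperclique in time
$N^{\max\{1,\alpha\}(t+2)+o(1)}$. We have $t+2<2t$. Since $t+2>\sqrt x$, we also
have
\[
\alpha(t+2)=2t+4-\frac{4(t+2)}{\sqrt x}<2t .
\]
This contradicts Conjecture~\ref{conj:hc} for $h=3$ and $s=2t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Fix any $L\ge3$. As $k/g(k)\to\infty$, Lemma~\ref{lem:subdivide} applies to all
sufficiently large $\ell$, both for directed and for undirected graphs. The
assumption of the theorem thus lets us detect round trips in $L$-layered graphs
in time $O(m^{2-\eps})$. Together with Lemma~\ref{lem:hc} this proves the first
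item.

For the second item, repeat vectors so that each of the $2t$ lists is indexed by
$U$. The halves of register $a$ select one vector from list $2a-1$ and one from
list $2a$. After adding coordinates in which all vectors are zero, we can split
the coordinates into $r=2c$ batches of the same size $\beta\le\log N$. The
schedule consists of $r$ rounds, each of which is the sequence
$\{1\},\dots,\{t\}$. Let $Q=\{0,1\}^\beta$ and $\qin=\qout=0$.

Consider the step that reads $a$ in round $p$, in either execution of the
schedule. Let $x\in\{0,1\}^\beta$ be the coordinatewise product of the two
vectors selected by $z_a$, restricted to batch $p$. The predicate for moving
from $q$ to $q'$ requires $q'=x$ if $a=1$, and $q'=q\wedge x$ if $a>1$. If $a=t$
it also requires $q'=0$. Round $p$ can be completed exactly when the product of
all $2t$ selected vectors vanishes on batch $p$. So the checker accepts exactly
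the solutions of the instance. The number of layers is the constant $2rt$. As
$|Q|\le N$ and $\rho=1$, equation~\eqref{eq:size} gives $M\le N^{t+3+o(1)}$,
which proves the second item.

For large $t$, depending only on $\eps$ and $h$, both exponents are smaller than
$2t-1$. So Conjecture~\ref{conj:hc} fails for every $h$, and
Conjecture~\ref{conj:ov} fails too. Finally, if the $k$-Cycle Hypothesis is
false, then the assumption of the theorem holds for some $\eps$.
\end{proof}

\section{Simulating checkers by taut walks}\label{sec:taut}
We now prove Lemma~\ref{lem:main}, beginning with a single register. For a pair
$(u,w)\in U^2$ and $0\le j\le r$ define the \emph{positions}
\[
\pi_j(u,w)=(r-j)u+jw,\qquad \pi_{r+j}(u,w)=(r-j)w-ju .
\]
The two formulas agree on $\pi_r$, and we have $\pi_0=ru$, $\pi_r=rw$ and
$\pi_{2r}=-ru$. All positions lie in the set
$Y=\{-r(B-1),\dots,r(B-1)\}^D$, which has at most $(2r)^D|U|$ elements.

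\begin{lemma}\label{lem:positions}
Let $1\le j\le2r$. For each $y\in Y$ at most $|U|$ pairs $(u,w)$ satisfy
$\pi_{j-1}(u,w)=y$. Moreover, the two positions $\pi_{j-1}(u,w)$ and
$\pi_j(u,w)$ determine $(u,w)$.
\end{lemma}

\begin{proof}
One of $u$ and $w$ has a non-zero coefficient in $\pi_{j-1}$, and is therefore
determined by $y$ and the other one. This gives the first claim. For $j\le r$
the second claim holds because
\[
\det\begin{pmatrix}r-j+1&j-1\\ r-j&j\end{pmatrix}=r\ne0 .
\]
For $j>r$ the same calculation applies, with $j-r$ in place of $j$ and $(w,-u)$
in place of $(u,w)$.
\end{proof}

For $1\le j\le2r$ the \emph{cost} of the $j$th move is the integer
\[
c_j(u,w)=\norm{\pi_j(u,w)-\pi_{j-1}(u,w)}^2-
\begin{cases}
2r\norm u^2&\text{if } j=1,\\
2r\norm w^2&\text{if } j=r+1,\\
0&\text{otherwise.}
\end{cases}
\]
We allow each move to use a different pair, as long as it starts where the
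previous move ended.

\begin{definition}
A \emph{closed walk} of a register is a sequence of pairs
$\zeta^j=(u^j,w^j)\in U^2$, for $j=1,\dots,2r$, such that
\[
\pi_j(\zeta^j)=\pi_j(\zeta^{j+1})\quad\text{for }1\le j<2r,
\qquad\text{and}\qquad u^{2r}=u^1 .
\]
Its cost is $\sum_{j=1}^{2r}c_j(\zeta^j)$. It is \emph{taut} if its cost is zero.
\end{definition}

\begin{lemma}\label{lem:taut}
Every closed walk has non-negative cost. It is taut if and only if
$\zeta^1=\dots=\zeta^{2r}$.
\end{lemma}

\begin{proof}
Put $u=u^1$ and $w=w^{r+1}$. Let $y_0=\pi_0(\zeta^1)$, and let
$y_j=\pi_j(\zeta^j)$ for $1\le j\le2r$. By the definition of a closed walk,
$y_{j-1}=\pi_{j-1}(\zeta^j)$ for all $j$, and
\[
y_0=ru,\qquad y_r=rw,\qquad y_{2r}=-ru .
\]
Write $\sigma_j=y_j-y_{j-1}$. The cost of the walk is
\begin{equation}\label{eq:cost}
\sum_{j=1}^{2r}\norm{\sigma_j}^2-2r\norm u^2-2r\norm w^2 .
\end{equation}
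The mean of $\sigma_1,\dots,\sigma_r$ is $w-u$, and the mean of
$\sigma_{r+1},\dots,\sigma_{2r}$ is $-(u+w)$. Hence
\begin{align*}
\sum_{j=1}^{r}\norm{\sigma_j-(w-u)}^2
  &=\sum_{j=1}^{r}\norm{\sigma_j}^2-r\norm{w-u}^2,\\
\sum_{j=r+1}^{2r}\norm{\sigma_j+(u+w)}^2
  &=\sum_{j=r+1}^{2r}\norm{\sigma_j}^2-r\norm{w+u}^2 .
\end{align*}
By the parallelogram law the two right-hand sides add up to~\eqref{eq:cost}. So
the cost is a sum of squares. It vanishes exactly when $\sigma_j=w-u$ for all
$j\le r$ and $\sigma_j=-(u+w)$ for all $j>r$, that is, exactly when
$y_j=\pi_j(u,w)$ for all $j$. This is the case if the sequence is constant.
Conversely, if it is the case, then $\zeta^j$ and $(u,w)$ have the same images
under $\pi_{j-1}$ and $\pi_j$. Lemma~\ref{lem:positions} then gives
$\zeta^j=(u,w)$ for every $j$.
\end{proof}

It remains to run $t$ such walks side by side, with one counter for their total
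cost.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $K=8rtDB^2$. A \emph{configuration} is a triple
\[
(y,e,q)\in Y^t\times\{-K,\dots,K\}\times Q .
\]
It records a position for each register, the cost so far, and a state. There is
a \emph{transition} from $(y,e,q)$ to $(y',e',q')$ at step $i$ if one can choose
pairs $\zeta_a\in U^2$, for $a\in R_i$, with the following properties.
\begin{enumerate}
\item[(i)] For $a\in R_i$ we have $y_a=\pi_{j(a,i)-1}(\zeta_a)$ and
$y'_a=\pi_{j(a,i)}(\zeta_a)$. For $a\notin R_i$ we have $y'_a=y_a$.
\item[(ii)] $e'=e+\sum_{a\in R_i}c_{j(a,i)}(\zeta_a)$.
\item[(iii)] Form a view $\phi$ by using $\zeta_a$ as $(u_a,w_a)$ for
$a\in R_i$, using $y_a/r$ as $w_a$ for $a\notin R_i$ with $j(a,i)=r$, and using
$-y_a/r$ as $u_a$ for $a\notin R_i$ with $j(a,i)=2r$. Then all entries of $\phi$
lie in $U$, and $P_i(q,\phi,q')$ holds.
\end{enumerate}

Each of the layers $V_1,\dots,V_{2T-1}$ is a copy of the set of configurations,
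and $V_0=U^t$. The edges from $V_{i-1}$ to $V_{i\bmod2T}$ are the transitions at
step $i$. Here a node $v\in V_0$ stands for the configuration $(rv,0,\qin)$ when
it is the tail of an edge, and for $(-rv,0,\qout)$ when it is the head.

\emph{Size.} There are at most $(2r)^{Dt}|U|^t(2K+1)|Q|$ configurations. Fix a
step and a configuration. By Lemma~\ref{lem:positions} at most $|U|^\rho$
choices of the pairs $\zeta_a$ are compatible with $y$, and its proof shows how
to list them. Such a choice determines $y'$ and $e'$, and there are $|Q|$ choices
of $q'$. Over all $2T$ steps this gives at most $M$ candidate edges. Each is
tested with one evaluation of a predicate and arithmetic on $(\log M)^{O(1)}$
bits. The number of nodes is also at most $M$.

\emph{An accepted witness gives a round trip.} Suppose that $z$ is accepted with
states $q_0,\dots,q_{2T}$. Start at the node $v=(u_1,\dots,u_t)$. At step $i$
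choose $\zeta_a=z_a$ for all $a\in R_i$ and move to state $q_i$. After this step
the position of every register $a$ is $\pi_{j(a,i)}(z_a)$. Thus $\phi=z|_i$, and
(iii) holds. There are $2rt$ moves in total, each of squared length at most
$4DB^2$, and the subtracted terms add up to at most $4rtDB^2$. So the counter
stays between $-K$ and $K$. By Lemma~\ref{lem:taut} its final value is zero. The
final configuration is $(-rv,0,\qout)$, so we are back at $v$.

\emph{A round trip gives an accepted witness.} Consider a round trip through
$v\in V_0$, and fix a valid choice of pairs for each of its edges. Let
$\zeta_a^j$ be the pair chosen when register $a$ is read for the $j$th time. The
position of $a$ starts at $rv_a$, ends at $-rv_a$, and does not change between
reads. So $\zeta_a^1,\dots,\zeta_a^{2r}$ is a closed walk. The counter starts
and ends at zero, so by (ii) the costs of these $t$ closed walks add up to zero.
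By Lemma~\ref{lem:taut} each of them is taut, and hence constant. Call its value
$z_a$. Then the position of $a$ after step $i$ is $\pi_{j(a,i)}(z_a)$, and the
view $\phi$ used at step $i$ is $z|_i$. By (iii), the states along the round
trip show that the checker accepts $z=(z_1,\dots,z_t)$.
\end{proof}

\section{Hardness of shortest cycles}\label{sec:shortest}
To prove Theorem~\ref{thm:bp} we use Lemma~\ref{lem:main} with a schedule whose
length grows with the input.

\begin{lemma}\label{lem:bp}
Given a nondeterministic branching program with $\nu$ variables and size $S$,
where $2\le S\le2^\nu$, one can build deterministically in time
$2^{\nu/2+O(\sqrt{\nu\log S})}$ an $L$-layered graph, for some $L\ge4$, that has
a round trip if and only if the program is satisfiable.
\end{lemma}

\begin{proof}
Let $t=\lceil\sqrt{\nu/\log S}\,\rceil$ and $b=\lceil\nu/(2t)\rceil$, and take
$D=1$ and $B=2^b$. A witness consists of $2tb\ge\nu$ bits, the first $\nu$ of
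which we regard as a truth assignment. The schedule consists of $r=S$ rounds,
each of which is the sequence $\{1\},\dots,\{t\}$. So $T=tS$ and $\rho=1$. The
states are the nodes of the program, with $\qin$ the source and $\qout$ the
sink. A step that reads $a$ may leave the state unchanged. It may also follow an
edge that is labelled by $1$, or by a literal whose variable lies in register
$a$ and which $z_a$ makes true.

If the checker accepts a witness, then its states trace a walk from the source
to the sink with only true labels. Conversely, an assignment accepted by the
program has an accepting path with fewer than $S$ edges. The checker can follow
the $p$th edge of this path in round $p$, and then stay at the sink.

The bound of Lemma~\ref{lem:main} satisfies
\[
\log M\le(t+3)b+O(t\log S)\le\frac\nu2+O\Bigl(\frac\nu t+t\log S\Bigr)
=\frac\nu2+O\bigl(\sqrt{\nu\log S}\bigr),
\]
where the last step uses $\log S\le\nu$. A predicate can be evaluated in time
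$(\nu S)^{O(1)}$, which is absorbed by the error term.
\end{proof}

The next lemma is proved in Section~\ref{sec:omitted}.

\begin{lemma}\label{lem:radius}
Let $G$ be an $L$-layered graph with at most $M$ nodes and at most $M$ edges,
where $3\le L\le M$ and $V_0\neq\emptyset$. In time $O(M\log M)$ one can build a
connected undirected graph whose radius is at most $L$ if and only if $G$ has a
round trip.
\end{lemma}

To \emph{unroll} a layered graph, add a layer $V_L$ with a copy $v'$ of each
$v\in V_0$, and redirect every edge that enters $v$ to $v'$. The result is
acyclic, and $v$ reaches $v'$ in it if and only if $v$ lies on a round trip of
the original graph.

\begin{proof}[Proof of Theorem~\ref{thm:bp}]
Let $G$ be the graph of Lemma~\ref{lem:bp}. Its numbers of layers, nodes and
edges are at most $M=2^{\nu/2+O(\sqrt{\nu\log S})}$, and $L=2tS$. Each of the
four assumptions lets us decide whether $G$ has a round trip.
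\begin{enumerate}
\item The girth of $G$ is $L$ if there is a round trip, and at least $2L$
otherwise. An approximation within a factor smaller than $2$ tells these cases
apart.
\item Apply Lemma~\ref{lem:subdivide}(b) with $\ell=L+1$. The shortest odd cycle
of $G'$ has length $\ell$ if and only if $G$ has a round trip.
\item Apply Lemma~\ref{lem:radius}.
\item Unroll $G$ and add two new nodes $x$ and $x'$. For each $v\in V_0$ insert
the edges $(x,v)$ and $(v',x')$, ask whether $x$ reaches $x'$, and delete the two
edges again. This takes $O(M)$ operations.
\end{enumerate}
In each case the graph has $2^{\nu/2+O(\sqrt{\nu\log S})}$ edges, which gives the
stated running time. For $S\le2^{\delta\nu}$ the exponent is
$(1-\eps/2+O(\sqrt\delta))\nu$. This is at most $(1-\delta)\nu$ when $\delta$ is
a sufficiently small constant.
\end{proof}

\section{Omitted proofs}\label{sec:omitted}
We finish with the two gadget lemmas and the comparison of the conjectures.

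\begin{proof}[Proof of Lemma~\ref{lem:subdivide}]
Call the edges from $V_{L-1}$ to $V_0$ \emph{closing} edges.

For (a), replace each closing edge by its own directed path of length
$\ell-L+1$. The new graph is $\ell$-layered, and its round trips correspond to
those of $G$.

For (b), take the graph from (a) and forget the directions. Along any cycle, the
number of edges used forwards minus the number used backwards is a multiple of
$\ell$. For an odd cycle this difference is odd, and hence non-zero. So an odd
cycle has length at least $\ell$, and if its length is $\ell$ then all its edges
are used in the same direction.

For (c), write $g=g(k)$ and forget the directions of $G$. Replace each closing
edge by a path of length $2k-g(L-1)$, which is more than $k$. Replace every other
edge by a path of length $g$. All these paths have length at least $2$, so $G'$
has at most twice as many edges as nodes. A round trip becomes a $C_{2k}$.
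Conversely, a $C_{2k}$ in $G'$ comes from an undirected cycle $C$ of $G$ with at
most one closing edge. Without its closing edges $G$ is bipartite. So if $C$ had
no closing edge, then $2g$ would divide $2k$, contrary to the definition of $g$.
Hence $C$ consists of one closing edge and a path from $V_0$ to $V_{L-1}$ with
exactly $L-1$ other edges. Each of these edges must go forwards, so $C$ is a
round trip.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:radius}]
Unroll $G$, forget the directions, and say that the nodes of $V_i$ are on
\emph{level} $i$. Give the nodes of $V_0$ distinct binary names of length
$\lceil\log M\rceil$. Then add the following, in this order.
\begin{itemize}
\item For each bit position $p$ and each $b\in\{0,1\}$, add a \emph{bit path}
with one node on each of the levels $1,\dots,L-1$. Join its first node to every
$v\in V_0$ whose $p$th bit is $b$. Join its last node to every $v'\in V_L$ for
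which the $p$th bit of $v$ is not $b$.
\item Add a path $f_1,\dots,f_{L-1}$ with $f_i$ on level $i$. Join $f_i$ to all
other nodes on level $i$, and join $f_1$ to all of $V_0$.
\item Add a path $x_1,\dots,x_L$ with $x_i$ on level $-i$, and join $x_1$ to all
of $V_0$.
\end{itemize}
The graph is connected and has $O(M\log M)$ edges. Every edge changes the level
by at most one, and the levels $-L$ and $L$ are non-empty. So only a node
$v\in V_0$ can have eccentricity at most $L$.

Such a node is within distance $L$ of every $x_i$, and within distance $2$ of all
of $V_0$. For $1\le i<L$ it is within distance $i+1\le L$ of all nodes on level
$i$, through $f_i$. For every other node $u\in V_0$ it reaches $u'$ in $L$ steps
along a bit path. So its eccentricity is at most $L$ if and only if it reaches
$v'$ in $L$ steps. A path that does so gains one level with every edge. It cannot
start with $f_1$, since it would then be stuck at $f_{L-1}$. It cannot follow a
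bit path, since no bit path is joined to both $v$ and $v'$. Hence it is a
directed path of the unrolled graph. Such a path exists if and only if $v$ lies
on a round trip.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weak}]
Suppose that Conjecture~\ref{conj:bp} fails for some $\delta>0$. We may assume
that $\delta\le1/2$. Encode a choice of $s$ vertices, or of $s$ vectors, by
$\nu=s\lceil\log N\rceil$ bits.

Whether $h$ of the chosen vertices are distinct and form a hyperedge can be
decided by a decision tree of size $O(N^h)$. Connecting $\binom sh$ such trees in
series gives a branching program of size $O(N^h)$ that accepts exactly the
$s$-hypercliques. For $s$-OV, a decision tree of size $O(N)$ decides whether the
vector chosen from a given list is zero in a given coordinate. Connect the $s$
trees of each coordinate in parallel, and connect the coordinates in series. For
$d\le c\log N$ the resulting program has size $O(N\log N)$.

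Take $s>h/\delta$ in the first case and $s>2/\delta$ in the second. For large $N$
the program has size at most $2^{\delta\nu}$, so the problem can be solved in
time $O(N^{(1-\delta)s})$. This works for every $h$ and every $c$, and in the
second case $s$ does not depend on $c$. So Conjecture~\ref{conj:hc} fails for
every $h$, and Conjecture~\ref{conj:ov} fails as well.
\end{proof}

\end{document}
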